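\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\cc{{\mathbb C}}
\def\zz{{\mathbb Z}}
\def\pp{{\mathbb P}}
\def\bb{{\mathbb B}}
\def\hh{{\mathbb H}}
\def\bs{\setminus}
\DeclareMathOperator{\Mod}{Mod}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Surfaces near the Bogomolov--Miyaoka--Yau line]
{Simply connected surfaces at bounded distance from the
Bogomolov--Miyaoka--Yau line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are simply connected minimal surfaces of general type
with $c_2$ arbitrarily large and $3c_2-c_1^2$ constant. We also show that,
outside two strips of bounded width, every lattice point between the Noether
line and the Bogomolov--Miyaoka--Yau line is realized by a simply connected
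Lefschetz fibration of genus $19$ over the sphere. This solves the geography
problem for simply connected minimal symplectic $4$-manifolds below the
Bogomolov--Miyaoka--Yau line up to an additive constant.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper concerns the Chern numbers of simply connected complex surfaces
and symplectic $4$-manifolds. We write $e$ for the Euler number and $\sigma$
for the signature, so that $c_2=e$, $c_1^2=2e+3\sigma$, and the holomorphic
Euler characteristic is $\chi=(e+\sigma)/4$. A minimal surface of general
type satisfies the Bogomolov--Miyaoka--Yau (BMY) inequality
$c_1^2\leq 3c_2$, that is, $c_1^2\leq 9\chi$, and equality holds only for
quotients of the ball \cite{Mi,Yau}. A simply connected surface of general
type therefore lies strictly below the line $c_1^2=9\chi$, and it is an old
problem to find out how close to this line it can be.

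Moishezon and Teicher \cite{Mo-Te} found simply connected surfaces of general
type with positive signature, and the ratio $c_1^2/c_2$ was raised by Chen
\cite{Ch1}, by Persson, Peters and Xiao \cite{P-P-X}, and by others. In
\cite{Ro-Ur} Roulleau and Urz\'ua proved that this ratio can be arbitrarily
close to $3$. Their theorem gives $9\chi-c_1^2=o(\chi)$. It leaves open
whether simple connectivity forces the difference $9\chi-c_1^2$ to tend to
infinity with $\chi$. We show that it does not.

\begin{thm}\label{main1}
There is an integer $D\geq1$ such that, for infinitely many values of $\chi$,
there exists a simply connected minimal projective surface of general type
with
$$c_1^2=9\chi-D,\qquad\text{equivalently}\qquad c_1^2=3c_2-4D.$$
The set of these values of $\chi$ has positive upper density.
\end{thm}

Thus no unbounded correction term can be added to the BMY inequality for
simply connected surfaces.
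\medskip

In the symplectic category one can say more. Stipsicz \cite{St} constructed
simply connected symplectic $4$-manifolds with $c_1^2/\chi$ tending to $9$.
The region of negative signature was filled, with very few exceptions, in
\cite{5a}, and parts of the region of positive signature were filled in
\cite{A-H-P}, leaving a gap below the BMY line which grows with $\chi$. For
Lefschetz fibrations of genus $g$ over $S^2$ the corresponding problem is to
find the range of the \emph{slope}
$$\frac{c_1^2+8(g-1)}{\chi+g-1}.$$
\c{C}engel and Korkmaz \cite{Ce-Ko} obtained slopes arbitrarily close to $2$,
and Baykur and Hamada \cite{Ba-Ha} obtained fibrations of positive signature,
whose slopes exceed $8$.

\begin{thm}\label{main2}
There is a constant $C$ such that every pair of integers $(x,y)$ with
$$2x+C\leq y\leq 9x-C$$
is the pair $(\chi,c_1^2)$ of a simply connected minimal symplectic
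$4$-manifold which is a Lefschetz fibration of genus $19$ over $S^2$ with
irreducible fibers. In particular, every rational number in $(2,9)$ is the
slope of such a fibration.
\end{thm}

\begin{cor}\label{maincor}
There is a constant $C'$ such that every pair of integers $(x,y)$ with
$0\leq y\leq 9x-C'$ is the pair $(\chi,c_1^2)$ of a simply connected minimal
symplectic $4$-manifold.
\end{cor}

If the BMY inequality holds for minimal symplectic $4$-manifolds of general
type, as is conjectured, then the upper bounds in these two statements are
optimal up to the value of the constant. We do not prove that inequality, and
we do not compute $D$, $C$ or $C'$.

Both theorems rest on base changes of fibered ball quotients, a method used by
Sommese \cite{So} and Chen \cite{Ch2} to construct surfaces over bases of
large genus. Here the base is an elliptic curve. It has unramified coverings
of arbitrarily large degree, and these can be turned into spheres by altering
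a bounded part of the fibration. A second alteration of bounded size then
disposes of the fundamental group.

In Section \ref{sec1} we derive from a lattice of Deligne and Mostow a ball
quotient fibered over an elliptic curve and having enough symmetries. Section
\ref{sec2} introduces twisted base changes of this fibration and describes
their Chern numbers and fundamental groups. Section \ref{sec3} contains two
constructions of Lefschetz fibrations. The results stated above are deduced in
Section \ref{sec4}.

\section{A ball quotient fibered over an elliptic curve}\label{sec1}

Let $P=\overline M_{0,5}$ be the moduli space of stable rational curves with
five marked points, that is, the del Pezzo surface of degree $5$. Its boundary
consists of ten curves $D_{ij}$, $1\leq i<j\leq5$, along which the points $i$
and $j$ come together. Put
$$
n_{ij}=9\quad\text{if } j\leq4,\qquad\qquad n_{i5}=3 .
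$$
These are the numbers $(1-\mu_i-\mu_j)^{-1}$ for the weights
$\mu=(\frac49,\frac49,\frac49,\frac49,\frac29)$. The weights add up to $2$ and
satisfy $\mu_i+\mu_j<1$ for all $i\neq j$, so the theorem of Deligne and
Mostow takes the following form.

\begin{thm}{\rm(\cite{De-Mo})}\label{DM}
There is a cocompact lattice $\Gamma\subset PU(2,1)$ with
$\bb^2/\Gamma\cong P$. The quotient map $\bb^2\to P$ has ramification index
$n_{ij}$ over $D_{ij}$ and is unramified over $P\bs\bigcup D_{ij}$.
\end{thm}

Let $p:P\to\overline M_{0,4}\cong\pp^1$ be the map which forgets the fourth
point (see \cite{Der} for forgetful maps between such ball quotients). Its
general fiber is $\pp^1$, and the curves $D_{14}$, $D_{24}$, $D_{34}$,
$D_{45}$ are sections. It has three singular fibers,
$$
D_{12}+D_{35},\qquad D_{13}+D_{25},\qquad D_{23}+D_{15},
$$
which we place over $t=0,1,\infty$. In each of them one component has index $9$
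and the other has index $3$.

\begin{prop}\label{ball}
There exist a smooth projective surface $X$ with $c_1^2(X)=3c_2(X)>0$, an
elliptic curve $E$, a finite group $H$ acting on $X$ and on $E$, and an
equivariant morphism $\alpha:X\to E$ with connected fibers, having the
following properties.
\begin{itemize}
\item[(i)] Every fiber of $\alpha$ has a component of multiplicity one.
\item[(ii)] Let $G$ be the kernel of the action of $H$ on $E$. A general fiber
$F$ has genus $g\geq2$, the group $G$ acts faithfully on $F$, and
$F/G\cong\pp^1$.
\item[(iii)] Some element $r\in H\bs G$ of order $3$ fixes the origin $o\in E$
and fixes pointwise a component of multiplicity one of $\alpha^{-1}(o)$.
\end{itemize}
\end{prop}

\proof The pullback of the function $t(t-1)$ to $\bb^2$ has zeros of orders
$3$ and $9$ and poles of orders $6$ and $18$. As $\bb^2$ is simply connected,
this function has a meromorphic cube root $w$, on which $\Gamma$ acts through
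a character of order dividing $3$. By Selberg's lemma the kernel of the
character contains a torsion-free normal subgroup $\Gamma_0$ of finite index
in $\Gamma$. Put $X=\bb^2/\Gamma_0$ and $H=\Gamma/\Gamma_0$. Then $X$ is a
smooth projective surface with $c_1^2=3c_2>0$, and $X\to X/H=P$ has the
ramification indices $n_{ij}$.

Let $X\stackrel{\alpha}{\to}E\to\pp^1$ be the Stein factorization of
$X\to P\to\pp^1$. The group $H$ acts on $E$, and $\alpha$ is equivariant. For
$t\in\pp^1$, the fibers of $\alpha$ over the points of $E$ lying above $t$ are
the connected components of the preimage of the connected curve $p^{-1}(t)$.
Hence $H$ permutes them transitively, and each of them maps onto $p^{-1}(t)$.

The function $w$ descends to $X$ and is algebraic over $\cc(t)$. Therefore
$E\to\pp^1$ factors through the elliptic curve $E_0:\ w^3=t(t-1)$, which is
totally ramified over $0,1,\infty$. On the other hand, the ramification index
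of $E\to\pp^1$ at a point $z$ divides the multiplicity of each component of
$\alpha^{-1}(z)$ in the corresponding fiber of $X\to\pp^1$. These
multiplicities equal $1$ if $z$ does not lie over $0,1,\infty$. Otherwise they
equal $3$ or $9$, and both values occur. So the index is $1$ in the first case
and $3$ in the second. It follows that $E\to E_0$ is unramified and that $E$
has genus one. It also follows that in the first case $\alpha^{-1}(z)$ is
reduced, and that in the second case its components of index $3$ have
multiplicity one. This proves (i).

The stabilizer of a general point of $E$ is $G$, so $F/G$ is a general fiber
of $p$. A nontrivial element of $G$ fixes only finitely many curves of $X$
pointwise, and a ball quotient contains no rational or elliptic curves. This
proves (ii).

Finally, let $R\subset X$ be an irreducible curve over $D_{35}$, and take
$o=\alpha(R)$ as the origin of $E$. The inertia group of $R$ is generated by
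an element $r$ of order $3$, which fixes $R$ pointwise and acts on its normal
bundle by a primitive cube root of unity. Since $R$ has multiplicity one in
$\alpha^{-1}(o)$, the element $r$ acts on $T_oE$ by the same root of unity.
This proves (iii). \qed
\medskip

By (iii), $r$ is an automorphism of order $3$ of the group $E$. It has three
fixed points, all of them killed by multiplication by $3$, and
$E/\langle r\rangle\cong\pp^1$.

\section{Twisted base change}\label{sec2}

\subsection{The construction}\label{2.1}
We keep the notation of Proposition \ref{ball}.

\begin{df}\label{twb}
A \emph{twisted base} is a closed oriented surface $W$, not necessarily
connected, with an orientation-preserving action of $H$ and an equivariant
orientation-preserving branched covering $\varphi:W\to E$, such that
\begin{itemize}
\item[(i)] the action is free outside a finite set, and $W/H$ is a sphere;
\item[(ii)] $\varphi$ is unramified over the critical values of $\alpha$.
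\end{itemize}
\end{df}

We give $W$ the complex structure pulled back from $E$, so that $H$ acts
holomorphically. By (ii), the fiber product $X_W=X\times_EW$ is smooth, and it
is projective because it is finite over $X$. Let $S_W$ be the minimal
resolution of $X_W/H$. This is a connected projective surface with a fibration
$$S_W\longrightarrow W/H\cong\pp^1$$
whose general fibers are fibers of $\alpha$. We call a fiber \emph{special} if
it lies over an $H$-orbit in $W$ with nontrivial stabilizers.

For $m\geq1$ let $W(m)$ be the quotient of $H\times E$ by the relation
$(hr,z)\sim(h,rz)$, with $H$ acting on the left, and put
$$\varphi(h,z)=h(3m\cdot z).$$
This map is well defined because multiplication by $3m$ commutes with $r$. It
is an unramified covering of degree $3|H|m^2$, and
$W(m)/H=E/\langle r\rangle$. So $W(m)$ is a twisted base. It has three orbits
with nontrivial stabilizers, represented by the points $(1,z)$ with $rz=z$.
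Each of these points has stabilizer $\langle r\rangle$ and is sent to $o$.

We now make some choices which do not depend on $m$. Take a small disc
$U\subset E$ around a general point, containing no critical value of $\alpha$
and satisfying $hU\cap U=\emptyset$ for $h\notin G$. Fix a $G$-equivariant
smooth trivialization $\alpha^{-1}(U)\cong F\times U$.

Let $\Pi=\pi_1(F)$, and let $\Phi$ be the group of all lifts of elements of
$G$ to the universal cover $\hh$ of $F$. There is an exact sequence
$$1\longrightarrow\Pi\longrightarrow\Phi\longrightarrow G\longrightarrow1,$$
whose second map we denote by $a\mapsto\bar a$. Since $\hh/\Phi=F/G$ is a
sphere, the Fuchsian group $\Phi$ is generated by finitely many elliptic
elements $a_1,\dots,a_s$. Put $g_j=\bar a_j$. These elements generate $G$, and
each of them has a fixed point on $F$. Choose a smaller disc $U_0\subset U$,
disjoint oriented arcs $\ell_1,\dots,\ell_s\subset U_0$, and disjoint arcs
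$\ell',\ell''\subset U\bs\overline U_0$.

Given positive integers $m_1,m_2,m_3$, start with the disjoint union of the
surfaces $W(m_i)$, and choose in $W(m_i)$ a sheet $U^i$ over $U$. The discs
$hU^i$, $h\in H$, are pairwise disjoint. For an arc $\ell\subset U$ let
$\ell^{\,i}$ be its lift to $U^i$. For every $h\in H$ perform the following
operations.
\begin{enumerate}
\item Cut along $h(\ell')^1$ and $h(\ell')^2$ and glue the edges crosswise. Do
the same with $h(\ell'')^2$ and $h(\ell'')^3$.
\item For $j=1,\dots,s$, cut along $h\ell_j^1$, and glue the left edge of
$h\ell_j^1$ to the right edge of $hg_j\ell_j^1$.
\end{enumerate}
The gluings commute with the action of $H$. They identify points having the
same image in $E$; in (2) this holds because $g_j$ acts trivially on $E$. On
the quotient by $H$, operation (1) forms the connected sum of three spheres,
and operation (2) changes nothing. The new ramification points lie over the
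translates of $U$. We have therefore obtained a twisted base
$W=W(m_1,m_2,m_3)$. Put
$$N=m_1^2+m_2^2+m_3^2.$$

The surface $S_W$ has $9+2s$ special fibers. Nine of them come from the fixed
points of $r$ in the three surfaces $W(m_i)$. The others lie over the
endpoints of the arcs $\ell_j^1$, where the stabilizer is $\langle g_j\rangle$
and the ramification index of $\varphi$ is the order $k_j$ of $g_j$.

\subsection{Chern numbers}

\begin{lem}\label{chern}
There are constants $b_1,b_2$, independent of $m_1,m_2,m_3$, such that
$$
c_1^2(S_W)=3N\,c_1^2(X)+b_1,\qquad c_2(S_W)=3N\,c_2(X)+b_2 .
$$
\end{lem}

\proof The covering $\varphi$ has degree $d=3|H|N$, and its ramification
divisor has degree
$$\rho=|H|\Bigl(4+2\sum_{j=1}^s\bigl(1-1/k_j\bigr)\Bigr),$$
which does not depend on the $m_i$. The map $X_W\to X$ has degree $d$, and its
ramification divisor consists of $\rho$ smooth fibers, counted with
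multiplicities. Hence
\begin{equation}\label{upstairs}
c_1^2(X_W)=d\,c_1^2(X)+4\rho(g-1),\qquad e(X_W)=d\,e(X)+2\rho(g-1).
\end{equation}

A neighborhood of a special fiber is obtained by resolving the quotient of a
neighborhood of a fiber of $X_W\to W$ by its stabilizer. These local models do
not depend on the $m_i$. Indeed, for the first nine fibers $\varphi$ is a local
isomorphism onto a neighborhood of $o$, so the model is the germ of $X$ along
$\alpha^{-1}(o)$ with the action of $r$. For the other fibers the model is
determined by $\ell_j$ and $g_j$.

Away from the special fibers $H$ acts freely on $X_W$. By additivity of the
Euler number, $e(S_W)-e(X_W)/|H|$ is therefore a sum of terms determined by
the local models.

Next let $q:X_W\to Z=X_W/H$ be the quotient map and $\nu:S_W\to Z$ the
resolution. We have $K_{X_W}=q^*(K_Z+\Delta)$, where $\Delta$ is the branch
divisor with the usual coefficients, and
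$$\nu^*(K_Z+\Delta)=K_{S_W}+V .$$
The $\mathbb Q$-divisor $V$ is supported on the special fibers and is
determined by the local models. So are the numbers $V^2$ and, by adjunction,
$K_{S_W}\cdot V$. Since
$$c_1^2(X_W)/|H|=(K_{S_W}+V)^2=c_1^2(S_W)+2K_{S_W}\cdot V+V^2,$$
the lemma follows from (\ref{upstairs}). \qed

\subsection{The fundamental group}
Let $b\in W/H$ be the image of an endpoint of $\ell_j^1$. Every fixed point
$x\in F$ of $g_j$ defines a holomorphic section of $S_W$ near $b$, as follows.
The set $\{x\}\times U$ is a component of the fixed locus of $g_j$ in
$\alpha^{-1}(U)$, and so it is a holomorphic section of $\alpha$ over $U$. Its
pullback to a neighborhood of the endpoint in $W$ is $g_j$-equivariant, and
descends to a local section of $X_W/H\to W/H$. This section meets the singular
locus in at most one point, and therefore lifts to the resolution. We call the
lift the \emph{section through $x$}.

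\begin{lem}\label{onto}
The homomorphism $\Pi\to\pi_1(S_W)$ induced by the inclusion of a general
fiber is surjective.
\end{lem}

\proof The fibration $S_W\to\pp^1$ has a local section near every point of the
base. For a fiber which is not special this follows from Proposition
\ref{ball}\,(i). For the fibers over the endpoints of the arcs $\ell_j^1$ it
has just been shown. For the remaining nine fibers, Proposition
\ref{ball}\,(iii) gives local coordinates $(u,v)$ on $X$ in which $\alpha=u$
and $r(u,v)=(\zeta u,v)$, where $\zeta$ is a primitive cube root of unity. The
quotient has coordinates $(u^3,v)$ and is fibered by $u^3$, so there is a
local section here too.

Let $B^\circ\subset\pp^1$ be the set of regular values and $S^\circ$ its
preimage. The group $\pi_1(S^\circ)$ surjects onto $\pi_1(S_W)$, and its
quotient by the image of $\Pi$ is $\pi_1(B^\circ)$. The latter group is
generated by meridians of the punctures. Each meridian has a lift which bounds
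a disc in a local section. Hence the quotient of $\pi_1(S_W)$ by the image of
$\Pi$ is trivial. \qed
\medskip

The next proof uses the description of fundamental groups as fiber products
which is standard for quotients of products of curves; see \cite{4a}.

\begin{prop}\label{finite}
The group $A=\Pi/[\Pi,\Phi]$ is finite, and $\pi_1(S_W)$ is a quotient of $A$
for all $m_1,m_2,m_3$.
\end{prop}

\proof The group $\Phi/[\Pi,\Phi]$ contains $A$ as a central subgroup of
finite index. By Schur's theorem its commutator subgroup is finite. Its
abelianization is finite as well, being generated by finitely many elements of
finite order. Thus $A$ is finite.

Let $B\subset W/H$ be the image of the part of $U^1$ lying over $U_0$, with
the endpoints of the arcs $\ell_j^1$ removed. Operation (2) glues the sheets
$hU^1$, $h\in G$, into a $G$-covering $\widetilde B\to B$. The part $S_B$ of
$S_W$ over $B$ is diffeomorphic to $(F\times\widetilde B)/G$. Let
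$\Psi=\pi_1(B)$, and let $\theta:\Psi\to G$ be the monodromy of the covering.
A suitably oriented meridian $y_j$ of an endpoint of $\ell_j^1$, joined to the
base point by a path avoiding the arcs, satisfies $\theta(y_j)=g_j$. In
particular $\theta$ is onto. If $\widehat B$ denotes the universal cover of
$B$, then $S_B$ is the quotient of $\hh\times\widehat B$ by the free action of
$$
\Lambda=\{(a,y)\in\Phi\times\Psi\ \mid\ \bar a=\theta(y)\}.
$$
Thus $\pi_1(S_B)=\Lambda$, and the fundamental group of the fiber is
$\Pi\times\{1\}$. Put
$$\Pi_0=\{k\in\Pi\ \mid\ (k,1)\text{ is trivial in }\pi_1(S_W)\}.$$
Since $\Lambda$ projects onto $\Phi$, the subgroup $\Pi_0$ is normal in
$\Phi$.

Let $a\in\Phi$ be any elliptic element with $\bar a=g_j$. Let
$\tilde x\in\hh$ be its fixed point, and $x\in F$ the image of $\tilde x$. The
element $(a,y_j)$ preserves $\{\tilde x\}\times\widehat B$. Its conjugacy
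class is therefore represented by the boundary of a small disc in the section
through $x$, and $(a,y_j)$ is trivial in $\pi_1(S_W)$.

Apply this to $a_j$ and to $ka_jk^{-1}$, where $k\in\Pi$. We find that
$$(ka_jk^{-1},y_j)\,(a_j,y_j)^{-1}=([k,a_j],1)$$
is trivial in $\pi_1(S_W)$. So the generators $a_j$ of $\Phi$ commute with
$\Pi$ modulo $\Pi_0$, which means that $[\Pi,\Phi]\subset\Pi_0$. By Lemma
\ref{onto} we have $\pi_1(S_W)=\Pi/\Pi_0$. \qed

\section{Lefschetz fibrations over the sphere}\label{sec3}

\subsection{Invariants}
All Lefschetz fibrations below have closed fibers of genus $g\geq3$ and only
nonseparating vanishing cycles; we refer to \cite{Go-St} for the general
theory. A \emph{positive word} is a product of right-handed Dehn twists $t_a$
along nonseparating curves. A nonempty positive word representing the identity
of the mapping class group $\Mod_g$ defines a Lefschetz fibration over $S^2$,
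whose total space is symplectic.

If a fibration over $S^2$ has $n$ critical points and signature $\sigma$, put
$\lambda=(\sigma+n)/4$, and call $(\lambda,n)$ the \emph{type} of the
fibration. From $e=4-4g+n$ we get
\begin{equation}\label{type}
\chi=\lambda-(g-1),\qquad c_1^2=12\lambda-n-8(g-1).
\end{equation}
In particular $\lambda$ is an integer, and the slope equals $12-n/\lambda$.
The type is additive under fiber sum.

Let $c_1,\dots,c_{2g+1}$ be the standard chain of curves on the fiber. The
relation
\begin{equation}\label{hyp}
(t_{c_1}\cdots t_{c_{2g}}\,t_{c_{2g+1}}^2\,t_{c_{2g}}\cdots t_{c_1})^2=1
\end{equation}
defines a fibration $Y_g$ on the plane blown up at $4g+5$ points. Its type is
$(g,8g+4)$, and its vanishing cycles normally generate the fundamental group
of the fiber. Relation (\ref{hyp}) and its conjugates express the inverse of
every nonseparating twist as a positive word. Hence every element of $\Mod_g$
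is represented by a nonempty positive word.

\subsection{From the torus to the sphere}

\begin{lem}\label{torus}
Let $Z\to T^2$ be a Lefschetz fibration with $n$ critical points and signature
$\sigma$. There are integers $n_0>0$ and $\sigma_0$ such that for every
$k\geq0$ there is a Lefschetz fibration of the same genus over $S^2$ with
$n_0+kn$ critical points and signature $\sigma_0+k\sigma$.
\end{lem}

\proof Choose an essential simple loop in $T^2$ missing the critical values,
and let $\beta$ be the monodromy along it. Cut $Z$ along the preimage of the
loop. We obtain a fibration $Z'$ over an annulus, whose boundary consists of
two oppositely oriented copies of the mapping torus of $\beta$. By Novikov
additivity $\sigma(Z')=\sigma$. Nonempty positive words for $\beta$ and
$\beta^{-1}$ define Lefschetz fibrations $V_+$ and $V_-$ over discs. Glue $k$
copies of $Z'$ end to end and close the two ends with $V_+$ and $V_-$; for
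$k=0$ glue $V_+$ directly to $V_-$. The result is fibered over $S^2$. All the
gluings are along entire boundary components, so its signature is
$\sigma(V_+)+\sigma(V_-)+k\sigma$. \qed
\medskip

We apply the lemma to the following fibration, which is modeled on the
Albanese map of the Cartwright--Steger surface \cite{C-K-Y}.

\begin{thm}{\rm(\cite[Theorem A]{B-S-S})}\label{BSS}
There is a Lefschetz fibration of genus $19$ over $T^2$ with three critical
points and nonseparating vanishing cycles, whose total space has signature $1$.
\end{thm}

\begin{cor}\label{upper}
There is a vector $v_1\in\zz^2$ such that, for every $k\geq0$, some Lefschetz
fibration of genus $19$ over $S^2$ has type $v_1+k\,(1,3)$.
\end{cor}

\subsection{The chain relation}
The other edge of the region in Theorem \ref{main2} comes from the relation in
the two-holed torus. This relation underlies the low slopes of \cite{Ce-Ko},
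and the commutator identity used below is of the kind found in \cite{B-K-M}.

Let $\widetilde M$ be the group with one generator $t_a$ for every isotopy
class of simple closed curves, subject to the relations
$t_at_bt_a^{-1}=t_{t_a(b)}$. For $f\in\widetilde M$ we have
$ft_af^{-1}=t_{f(a)}$. Consequently twists along disjoint curves commute in
$\widetilde M$, a conjugate of a positive word is a positive word of the same
length, and the kernel $\mathcal Z$ of $\widetilde M\to\Mod_g$ is central.

Let $a,b,c$ be a chain of three curves, and let $d_1,d_2$ be the boundary
curves of its neighborhood. The chain relation says that
$$z=(t_at_bt_c)^4\,t_{d_1}^{-1}t_{d_2}^{-1}$$
belongs to $\mathcal Z$. We need the signature of relators introduced by Endo
and Nagami.

\begin{thm}{\rm(\cite{En-Na})}\label{EN}
There is a homomorphism $I:\mathcal Z\to\zz$ whose value on a positive word is
the signature of the corresponding Lefschetz fibration. It satisfies
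$I(z)=-6$.
\end{thm}

\begin{lem}\label{lower}
For each $g\geq3$ there is a vector $v_2\in\zz^2$ such that, for every
$l\geq0$, some Lefschetz fibration of genus $g$ over $S^2$ has type
$v_2+l\,(1,10)$.
\end{lem}

\proof Choose the chain so that its neighborhood has connected complement.
Then both $d_1\cup a$ and $c\cup d_2$ have connected complement, so some
mapping class sends $d_1$ to $c$ and $a$ to $d_2$. Let $f$ and $f'$ be
nonempty positive words for this class and its inverse. Then
$ff'\in\mathcal Z$. Put $u=t_{d_1}t_a^{-1}$, so that
$fu^{-1}f^{-1}=t_{d_2}t_c^{-1}$.

Moving one letter $t_a$ and one letter $t_c$ to the right, we can write
$(t_at_bt_c)^4=v\,t_at_c$, where $v$ is a positive word of length $10$. The
curves $a,c,d_1,d_2$ are disjoint and $z$ is central. Hence
$$
v^l=z^l\,u^l\,(t_{d_2}t_c^{-1})^l=z^l\,u^lfu^{-l}f^{-1},
$$
and therefore
$$
v^l\cdot f\cdot(u^lf'u^{-l})=z^l\,u^l(ff')u^{-l}=z^l\,ff' .
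$$
The left-hand side is a positive word with $10l$ more letters than $ff'$. By
Theorem \ref{EN}, the signature of the corresponding fibration is
$I(ff')-6l$. Its type thus exceeds that of $ff'$ by $l\,(1,10)$. \qed

\section{Geography}\label{sec4}

\subsection{Proof of Theorem \ref{main1}}
By Gauss's theorem, every positive integer $N\equiv3\pmod8$ is a sum of three
odd squares. For each such $N$ choose positive $m_1,m_2,m_3$ with
$\sum m_i^2=N$, and let $S_N$ be the surface constructed in Section \ref{2.1}.
Since $c_1^2(X)=9\chi(X)$, Lemma \ref{chern} gives constants $b$ and $D_0$
such that
$$
\chi(S_N)=3N\chi(X)+b,\qquad c_1^2(S_N)=9\chi(S_N)-D_0 .
$$
For large $N$ we have $p_g(S_N)>0$ and $c_1^2(S_N)>0$, so $S_N$ is of general
type. Passing to the minimal model $S_N'$ preserves $\chi$ and the fundamental
group and does not decrease $c_1^2$. Together with the BMY inequality this
gives
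$$0\leq 9\chi(S'_N)-c_1^2(S'_N)\leq D_0 .$$

By Proposition \ref{finite}, the order $k_N$ of $\pi_1(S'_N)$ is at most
$|A|$. The universal cover $T_N$ of $S'_N$ is thus a simply connected minimal
projective surface of general type. Putting $D_N=9\chi(T_N)-c_1^2(T_N)$, we
have
$$
\chi(T_N)=k_N\bigl(3N\chi(X)+b\bigr),\qquad 0\leq D_N\leq|A|\,D_0 .
$$
Moreover $D_N\neq0$, since $T_N$ is not a ball quotient. The pair $(k_N,D_N)$
takes finitely many values. One value $(k,D)$ is therefore taken on a set of
integers $N$ of positive upper density. On this set $\chi(T_N)$ is an
increasing affine function of $N$, and the theorem follows. \qed

\subsection{Proof of Theorem \ref{main2}}
Let $g=19$, so that $Y_g$ has type $(19,156)$. Take the fiber sum of a
fibration from Corollary \ref{upper}, a fibration from Lemma \ref{lower}, and
$j$ copies of $Y_g$, where $1\leq j\leq7$. Its type is
\begin{equation}\label{sum}
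v_1+v_2+j\,(19,156)+k\,(1,3)+l\,(1,10),\qquad k,l\geq0 .
\end{equation}
The fundamental group of the total space is a quotient of that of the fiber in
which the vanishing cycles of $Y_g$ die, so it is trivial. The total space is
minimal by Usher's theorem \cite{Us} that a fiber sum of nontrivial relatively
minimal Lefschetz fibrations is minimal.

Use the coordinates $\xi=n-3\lambda$ and $\eta=10\lambda-n$. They identify the
lattice of pairs $(\lambda,n)$ with the lattice of integer pairs $(\xi,\eta)$
satisfying $\xi+\eta\equiv0\pmod7$. The vectors $(19,156)$, $(1,3)$ and
$(1,10)$ become
$$(99,34),\qquad(0,7),\qquad(7,0).$$
Since $99\equiv1\pmod7$, the choice of $j$ produces any prescribed residue of
$\xi$ modulo $7$, and this determines the residue of $\eta$. Hence every point
of the lattice with $\xi$ and $\eta$ larger than a fixed constant has the form
(\ref{sum}). By (\ref{type}),
$$
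9\chi-c_1^2=\xi-18,\qquad c_1^2-2\chi=\eta-108,
$$
and the first assertion follows.

If $\tau\in(2,9)$ is rational, choose a large integer $\lambda$ for which
$n=(12-\tau)\lambda$ is an integer. Then $\xi=(9-\tau)\lambda$ and
$\eta=(\tau-2)\lambda$ are both large, and we obtain a fibration of slope
$\tau$. \qed

\subsection{Proof of Corollary \ref{maincor}}
By \cite[Theorem A]{5a}, all but at most four pairs of integers $(x,y)$ with
$0\leq y\leq8x-2$ are realized by simply connected minimal symplectic
$4$-manifolds. The condition $0\leq y\leq9x-C'$ implies $x\geq C'/9$. Take
$C'\geq C$ so large that this excludes the exceptional pairs and guarantees
$2x+C\leq8x-2$. Every pair in question is then covered either by \cite{5a} or
by Theorem \ref{main2}. \qed

\end{document}
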